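\documentclass[10pt]{amsart}
\usepackage{latexsym,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\OO{{\mathcal O}}
\def\symm{\mathfrak{S}}
\def\hgt{\mathrm{ht}}
\def\Real{\mathrm{Re}}

\begin{document}

\title[Degenerate endomorphisms]{Degenerate cohomology endomorphisms of flag manifolds in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple group $G$ and parabolic subgroup $P$, we decide whether $H^*(G/P;\QQ)$ has a graded endomorphism that is neither invertible nor zero in positive degrees. There are none in the five exceptional types. In the classical types they factor through the cohomology of a projective space or of a sphere, apart from one family in type $D$. The proofs follow an endomorphism along Springer's regular eigenvectors and their Galois conjugates.
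\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove three theorems (Theorems~\ref{exceptional}, \ref{typeAB}, \ref{typeD}) which together decide, for every generalized flag manifold, whether its rational cohomology has a {\it degenerate} endomorphism (Definition~\ref{degenerate}). This section recalls the problem and states the answers.

\subsection{The rigidity problem}

Let $G$ be a simple complex algebraic group with Weyl group $W$, and let $P$ be a proper parabolic subgroup with Weyl group $K\subset W$. The reflection representation $V$ of $W$ is the complexification of a rational one. Choose basic invariants $f_1,\ldots,f_\ell\in\QQ[V]^W$ of degrees $d_1\le\cdots\le d_{\ell-1}<d_\ell=h$, where $h$ is the {\it Coxeter number}. Borel \cite{Borel} identified $H^*(G/P;\QQ)$ with
$$
H=H(W,K):=\QQ[V]^K/(f_1,\ldots,f_\ell).
$$
We grade $H$ by polynomial degree, so that $H_k=H^{2k}(G/P;\QQ)$. Types $B$ and $C$ give the same algebras. All endomorphisms are graded $\QQ$-algebra endomorphisms.

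Some endomorphisms are evident. One can multiply each $H_k$ by $t^k$, or apply a symmetry of the pair $(W,K)$. The problem of finding all the others arose in the study of self-maps and fixed points of $G/P$. It has two parts: to find the automorphisms, and to find the endomorphisms that are not invertible. We are concerned with the second part.

\begin{definition}\label{degenerate}
An endomorphism of $H$ is {\it trivial} if it vanishes in all positive degrees. It is {\it degenerate} if it is neither trivial nor invertible.
\end{definition}

The closest earlier results known to us concern special families.
\begin{enumerate}
\item[$\bullet$] For the Grassmannian of $k$-planes in $\CC^n$, the problem goes back to O'Neill \cite{ONeill}. Glover and Homer \cite{GH1} solved it for $k$ small compared with $n$. Hoffman \cite{Hoffman} found all endomorphisms that are nonzero on $H_1$. The remaining assertion, that there are no degenerate endomorphisms, is known as {\it Homer's conjecture}.
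\item[$\bullet$] For partial flag manifolds of type $A$, Glover and Homer \cite{GH2} found the projective endomorphisms recalled below, and obtained a classification in certain ranges. Automorphisms are studied in \cite{HH}.
\item[$\bullet$] Outside type $A$, Papadima \cite{Papadima} treated the full flag manifolds, and Duan \cite{Duan} gave a partial classification for $SO(2n)/U(n)$.
\end{enumerate}

\subsection{The classification}

In the exceptional types the answer is the simplest possible.

\begin{theorem}\label{exceptional}
If $W$ has type $E_6,E_7,E_8,F_4$ or $G_2$, then $H(W,K)$ has no degenerate endomorphism, for any $K$.
\end{theorem}

In types $A_{n-1},B_n,D_n$ we use the usual coordinates $x_1,\ldots,x_n$. Up to an automorphism of the root system, $K$ is a product of symmetric groups acting on disjoint sets of indices, together with at most one factor of type $B$ or $D$ acting on the remaining indices. We call all these sets the {\it blocks} of $K$.

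In types $A$ and $B$ one has $x_i^h=0$ in the coinvariant algebra. Suppose that $K$ fixes $x_i$. Suppose also that $p\in V$ is a zero of $f_1,\ldots,f_{\ell-1}$ at which all elements of $\QQ[V]^K$ take rational values. Then
$$
g\longmapsto g(p)\,x_i^{\deg g}
$$
defines an endomorphism of $H$, which we call {\it projective}. It is degenerate when $p\ne0$ and $H\ne\QQ[x_i]$. In type $A$, such a point $p\neq0$ amounts to a factorization of a binomial $t^n-\lambda$ over $\QQ$ whose factors have the block sizes as degrees.

Call an endomorphism {\it spherical} if its image is $\QQ\oplus\QQ u$, where $u\ne0$ has degree $h/2$ and $u^2=0$.

\begin{theorem}\label{typeAB}
Let $W$ have type $A_{n-1}$ or $B_n$. Every degenerate endomorphism of $H(W,K)$ is projective, unless $(W,K)=(B_n,\symm_n)$ with $n\ge3$ odd. In that case degenerate endomorphisms exist, and they are all spherical.
\end{theorem}

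\begin{theorem}\label{typeD}
Let $n\ge4$. The algebra $H(D_n,K)$ has a degenerate endomorphism if and only if
\begin{enumerate}
\item[(i)] $K=\symm_{n-1}$, or
\item[(ii)] $n$ is even, and $K=\symm_n$ or $K=D_{n-1}$.
\end{enumerate}
In case {\rm(ii)} all degenerate endomorphisms are spherical.
\end{theorem}

In case (i) we construct a retraction onto the cohomology of a spinor variety, but we do not list all the degenerate endomorphisms. We also make no claim about automorphisms.

\subsection{Generalized Grassmannians}

When $P$ is maximal, $H_1$ is a line, and the degenerate endomorphisms are the nontrivial ones that kill it (Lemma~\ref{height}). A projective endomorphism is then never degenerate. So the three theorems determine the exact range of validity of Homer's conjecture among all Lie types.

\begin{corollary}
Let $P$ be maximal. Every endomorphism of $H^*(G/P;\QQ)$ that vanishes on $H^2$ is trivial, with exactly these exceptions:
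\begin{enumerate}
\item[$\bullet$] the quadrics of dimension $6,10,14,\ldots$;
\item[$\bullet$] the spaces $Sp(n)/U(n)$ and $SO(2n+1)/U(n)\cong SO(2n+2)/U(n+1)$ with $n\ge3$ odd.
\end{enumerate}
\end{corollary}

In particular, on every other generalized Grassmannian, and on every flag manifold of exceptional type, a self-map of degree zero has Lefschetz number $1$.

\section{Springer's regular elements and their Galois conjugates}
\label{Springer-section}

We first show how an endomorphism of $H$ acts on the eigenvectors of Coxeter elements. Evaluation at these vectors is familiar from the quantum cohomology of Grassmannians \cite{ST}. The interplay of regular elements with Galois automorphisms is used, for character values, in \cite[\S4]{Springer} and \cite[\S4]{BRS}.

Put $R=\QQ[V]^K$. An invariant inner product identifies $H_1$ with the rational vectors fixed by $K$, and $K$ is the pointwise stabilizer of $H_1$ in $W$. Since $H$ is the $K$-fixed part of the coinvariant algebra, membership in the ideal $I=(f_1,\ldots,f_\ell)$ can be tested in $\CC[V]$. For a rational linear form $\eta$, let $\hgt(\eta)$ be the number of positive roots not orthogonal to $\eta$.

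\begin{lemma}\label{height}
One has $\eta^k\notin I$ if and only if $k\le\hgt(\eta)$. An endomorphism $\varphi$ of $H$ is invertible if and only if it is injective on $H_1$.
\end{lemma}

\begin{proof}
We may take $\eta$ dominant. It is then an ample class on a flag manifold of dimension $\hgt(\eta)$, whose cohomology embeds in the coinvariant algebra. This gives the first assertion. If $\varphi$ is injective on $H_1$, its image contains an ample class, so it is nonzero in the top degree. By Poincar\'e duality it is injective.
\end{proof}

A vector is {\it regular} if it lies on no reflecting hyperplane, or equivalently if its stabilizer in $W$ is trivial.

\begin{theorem}[{Springer \cite[3.2, 3.4, 4.2]{Springer}}]\label{Springer}
Let $\xi$ be a primitive $d$th root of unity. For any finite reflection group, the common zero set of the $f_i$ with $d\nmid d_i$ is the union of the $\xi$-eigenspaces of the group elements. The maximal eigenspaces are conjugate, and have dimension $|\{i:d\mid d_i\}|$. If an element has a regular $\xi$-eigenvector, then its eigenspace is maximal, and its centralizer acts faithfully there as a reflection group whose basic invariants are the $f_i$ with $d\mid d_i$.
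\end{theorem}

Let $\zeta=e^{2\pi\sqrt{-1}/h}$. A Coxeter element has the eigenvalues $\zeta^{d_i-1}$, and it has a regular $\zeta$-eigenvector \cite[V.6]{Bourbaki}. Choose this vector over $\QQ(\zeta)$, and let $\OO$ be its $W$-orbit. For $v\in\OO$, let $c_v$ be the unique element of $W$ with $c_vv=\zeta v$.

By Theorem~\ref{Springer}, the curve
$$
C:=\{f_1=\cdots=f_{\ell-1}=0\}\subset V
$$
consists of the $|W|/h$ lines through the points of $\OO$. The differentials $df_i$ are independent at regular vectors, so this complete intersection is generically reduced, and hence reduced. Thus
\begin{equation}\label{reduced}
\text{a homogeneous polynomial vanishing on $\OO$ lies in }(f_1,\ldots,f_{\ell-1}).
\end{equation}

As $R$ is a polynomial ring, an endomorphism $\varphi$ of $H$ lifts to an endomorphism $\Phi$ of $R$. Let $F:V/K\to V/K$ be the corresponding map. It is defined over $\QQ$ and commutes with scalars. Each $\Phi(f_i)$ lies in the ideal generated by the $f_j$ with $d_j\le d_i$. So $F$ preserves $C/K$, and $\Phi(f_\ell)=\lambda f_\ell$ on $C$ for some $\lambda\in\QQ$.

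\begin{lemma}\label{lambda}
The endomorphism $\varphi$ is trivial if and only if $\lambda=0$.
\end{lemma}

\begin{proof}
If $\lambda=0$, then $F$ maps $C/K$ to the origin, and $\varphi$ is trivial by \eqref{reduced}. Conversely, $R$ is generated in degrees below $h$, because $K$ is a proper parabolic subgroup. If $\varphi$ is trivial, then $\Phi$ sends these generators into $(f_1,\ldots,f_{\ell-1})$, and so $\lambda=0$.
\end{proof}

It follows that the powers of a degenerate $\varphi$ are degenerate. For large $k$ one has $H=\ker\varphi^k\oplus\varphi^k(H)$, the sum of an ideal and a subalgebra. Projection onto the subalgebra is a degenerate idempotent endomorphism, which we call the {\it idempotent of $\varphi$}.

For $v\in\OO$, let $N_v$ be the space of rational linear forms vanishing at $v$. Such a form also vanishes at each Galois conjugate $\sigma(v)$, and these conjugates span the eigenspaces of $c_v$ for the primitive $h$th roots of unity. Hence $N_v\otimes\CC$ is the sum of the other eigenspaces. Since the $\sigma(v)$ are mutually orthogonal, a rational form $\eta$ satisfies
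\begin{equation}\label{distance}
\mathrm{dist}(\eta,N_v)^2=\sum_{\sigma\in\mathrm{Gal}(\QQ(\zeta)/\QQ)}\frac{|\sigma(\eta(v))|^2}{\|\sigma(v)\|^2}.
\end{equation}

\begin{proposition}\label{Galois}
Let $\varphi$ be nontrivial, and put $U_0=H_1\cap\ker\varphi$.
\begin{enumerate}
\item[(i)] For each $v\in\OO$, the point $F(v)$ is represented by $sv'$ with $v'\in\OO$ and $s^h=\lambda$. One has $U_0\subset N_{v'}$.
\item[(ii)] If all the exponents $d_i-1$ are prime to $h$, then $\varphi$ is invertible.
\item[(iii)] Suppose that only one of the subspaces $N_v$ contains $U_0$. Then for $\eta\in\varphi(H_1)$, the distance from $\eta$ to $N_v$ is the same for all $v\in\OO$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertion holds because $f_\ell(F(v))=\lambda f_\ell(v)$. For $\omega\in H_1$ and $\eta=\varphi(\omega)$ one has $\eta(v)=s\,\omega(v')$. As $s\ne0$, this gives $U_0\subset N_{v'}$. In (ii) all the $N_{v'}$ are zero, so Lemma~\ref{height} applies.

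For (iii), apply $\sigma$ to the equation $\eta(v)^h=\lambda\,\omega(v')^h$. Since $\lambda$ is rational, one finds $|\sigma(\eta(v))|=|\lambda|^{1/h}|\sigma(\omega(v'))|$. The norms $\|\sigma(v)\|$ do not depend on $v\in\OO$, so \eqref{distance} gives
$$
\mathrm{dist}(\eta,N_v)=|\lambda|^{1/h}\,\mathrm{dist}(\omega,N_{v'}).
$$
By hypothesis $N_{v'}$ does not depend on $v$.
\end{proof}

We next move from the curve to a surface. Assume $\ell\ge3$ and $W\ne D_4$, so that $d_{\ell-2}<d_{\ell-1}$. Put
$$
Y:=\{f_1=\cdots=f_{\ell-2}=0\},\qquad a:=f_{\ell-1},\qquad b:=f_\ell.
$$
Then $F$ preserves $Y/K$. If $\varphi$ is nontrivial, there are $\lambda'\in\QQ$ and $\mu\in R$ with
$$
\Phi(a)=\lambda'a,\qquad\Phi(b)=\lambda(b+\mu a)\qquad\text{on }Y.
$$
Define the {\it period} of a line $\CC v\subset C$ to be the order $\delta$ of the group $\{z\in\CC^\times:zv\in Kv\}$. It divides $h$. It is less than $h$, since a Coxeter element fixes no nonzero vector and so does not lie in $K$.

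\begin{proposition}\label{dichotomy}
Let $\varphi$ be nontrivial.
\begin{enumerate}
\item[(I)] If $\lambda'\ne0$, then for each $k\ge1$ the space $H_1\cap\ker\varphi^k$ vanishes on some irreducible component of $Y$.
\item[(II)] If $\lambda'=0$, then $F$ maps each component $Y'$ of $Y$ into the image of a single line $\CC v\subset C$. Let $\delta$ be its period, let $m=h/\delta$, and scale $v$ so that $b(v)=\lambda$. If $Y'$ is normal, there is a homogeneous $u\in\CC[Y']$ of degree $\delta$ such that, on $Y'$,
\begin{equation}\label{power}
u^m=b+\mu a,\qquad\Phi(g)=g(v)\,u^{\deg(g)/\delta}
\end{equation}
for all homogeneous $g\in R$. Here $g(v)=0$ unless $\delta$ divides $\deg g$. The function $u$ is fixed by the stabilizer of $Y'$ in $K$. If $Y'$ is defined over $\QQ$, then $u$ is a scalar multiple of an element of $\QQ[Y']$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\lambda'\ne0$, the origin is the only point of $Y/K$ that $F^k$ sends to the origin. So $F^k$ is finite on $Y/K$, and its image contains a component. This proves (I).

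If $\lambda'=0$, then $F$ maps $Y'$ into $C/K$, and dominantly onto one of its components. The normalization of that component has the coordinate $t^\delta$, where $tv$ runs over the line. When $Y'$ is normal the map lifts to the normalization, and we let $u$ be the pullback of $t^\delta$. This gives \eqref{power}.

The exponents $\deg(g)/\delta$ with $g(v)\ne0$ have greatest common divisor $1$. So $u$ is a constant times a ratio of two elements of $R$, which gives the last two assertions.
\end{proof}

\section{Proof of Theorem~\ref{exceptional}}

In types $E_8,F_4,G_2$ the exponents are prime to $h$, and Proposition~\ref{Galois}(ii) finishes the proof. In types $E_6,E_7$ we proceed in two steps.

\begin{proposition}\label{killsH1}
In types $E_6$ and $E_7$, a degenerate endomorphism $\varphi$ vanishes on $H_1$.
\end{proposition}

\begin{proof}
Let $\eta\in\varphi(H_1)$.

In type $E_7$ each $N_v$ is a line, the $(-1)$-eigenspace of $c_v$. Since $U_0\ne0$, Proposition~\ref{Galois}(iii) applies. Thus $\mathrm{dist}(\eta,N_v)^2$ equals its average over $\OO$, which is $\frac67\|\eta\|^2$. Therefore the invariant quartic
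$$
\xi\longmapsto\sum_{v\in\OO}\left(\mathrm{dist}(\xi,N_v)^2-\tfrac67\|\xi\|^2\right)^2
$$
vanishes at $\eta$. This quartic is not identically zero. As $4$ is not a degree of $E_7$, it is a multiple of $\|\xi\|^4$. So $\eta=0$.

In type $E_6$ the degrees are $2,5,6,8,9,12$. By Theorem~\ref{Springer}, the invariants of degrees $2,5,8$ cut out the union of the three-dimensional eigenspaces $E$ of the elements $c_v^4$ for the eigenvalue $\zeta^4$. One has $V=E\oplus\overline E$, so a nonzero rational form does not vanish on $E$.

The centralizer acting on $E$ is the irreducible group $G_{25}$, which is generated by reflections of order $3$. In suitable coordinates its invariant of degree $6$ is
$$
z_1^6+z_2^6+z_3^6-10(z_1^3z_2^3+z_1^3z_3^3+z_2^3z_3^3);
$$
see \cite{Springer,LT}. This defines a smooth plane curve. Hence the components of $Y$ are the normal surfaces $Y\cap E$, and each spans its space $E$. Case (I) of Proposition~\ref{dichotomy} would force $U_0=0$, so we are in case (II). By \eqref{power}, $|\eta|$ is constant on $\OO\cap E$.

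Let $r\in G_{25}$ be a reflection. Write $\eta|_E=\eta'+\eta''$, where $\eta'$ is fixed by $r$ and $\eta''$ is a multiple of the equation of the mirror. For $v\in\OO\cap E$, the three numbers $\eta'(v)+z\eta''(v)$ with $z^3=1$ have equal moduli. This forces $\eta'(v)\eta''(v)=0$. If $\eta''\ne0$, then $\eta''(v)\ne0$ for all such $v$, by regularity. So $\eta'$ vanishes on the spanning set $\OO\cap E$, and $\eta'=0$.

In either case $r$ multiplies $\eta|_E$ by a scalar. By irreducibility $\eta|_E=0$, and hence $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exceptional}]
Suppose that $\varphi$ is degenerate, in type $E_6$ or $E_7$. By Propositions~\ref{killsH1} and \ref{Galois}(i), one has $H_1\subset N_{v'}$ for some $v'\in\OO$.

In type $E_7$ it follows that $c_{v'}^2\in K$. By Theorem~\ref{Springer}, some degree of $K$ is divisible by $9$, so $K=E_6$. In type $E_6$ it follows that $c_{v'}^3\in K$. This element has the eigenvalue $\sqrt{-1}$ twice, so two degrees of $K$ are divisible by $4$, and $K$ is $D_4$ or $D_5$.

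\smallskip
\noindent{\bf Case 1.} $(W,K)=(E_6,D_4)$.

In Bourbaki's numbering take $K=\langle s_2,s_3,s_4,s_5\rangle$. The element $s_2s_3s_5\in K$ inverts the Coxeter element $s_2s_3s_5s_1s_4s_6$. So the image in $V/K$ of the $\zeta$-eigenline of the latter is stable under complex conjugation.

Since $F$ is real, it maps this line to another stable line, the image of some $\CC v'$ with $N_{v'}=H_1$. Thus $k\overline{v'}\in\CC v'$ for some $k\in K$. By regularity, $kc_{v'}^{-1}k^{-1}=c_{v'}$. This is impossible, since on $N_{v'}$ the element $k$ acts trivially while $c_{v'}$ has order $3$.

\smallskip
\noindent{\bf Case 2.} $(W,K)=(E_6,D_5)$.

By Chaput, Manivel and Perrin \cite[\S5]{CMP}, $H$ has generators $x,s$ of degrees $1,4$ and relations
$$
3xs^2-6x^5s+2x^9,\qquad s^3-12x^8s+5x^{12}.
$$
As $\varphi(x)=0$, the class $\varphi(s)$ is nonzero and has cube zero. Since $x^{12}\ne0$, it is proportional to $s+qx^4$ for some $q\in\QQ$. Setting $x=1$, we need
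$$
(s+q)^3=(s^3-12s+5)+\tau(3s^2-6s+2)
$$
for some $\tau$. This gives $\tau=q$ and $q^2+2q+4=0$, which has no real root.

\smallskip
\noindent{\bf Case 3.} $(W,K)=(E_7,E_6)$.

By \cite[\S5]{CMP}, $H$ has generators $x,s,t$ of degrees $1,5,9$ and relations
\begin{gather*}
s^2-10sx^5+2tx+4x^{10},\qquad 2st-12sx^9+2tx^5+5x^{14},\\
t^2+922sx^{13}-198tx^9-385x^{18}.
\end{gather*}
As $\varphi(x)=0$, one has $\varphi(s)^2=\varphi(t)^2=0$. The only relation of degree $10$ involves $t$, so $\varphi(s)=0$. Hence $\varphi(t)\ne0$.

Set $x=1$ and eliminate $t$ using the first relation. Then $\varphi(t)$ becomes a nonzero polynomial in $s$ of degree at most $2$. The other two relations become scalar multiples of
$$
A=s^3-9s^2+6s-1,\qquad B=s^4-20s^3+504s^2-352s+60,
$$
and $\varphi(t)^2$ is a linear combination of $A$ and $B$. A cubic is not a square, so after scaling $(s^2+ps+q)^2=B+\tau A$ with $p,q,\tau\in\QQ$. Comparing coefficients gives
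$$
2p=\tau-20,\qquad 2pq=6\tau-352,\qquad q^2=60-\tau.
$$
Therefore $q^3-6q^2-40q+8=0$, which has no rational root.
\end{proof}

\section{Trinomials and proof of Theorem~\ref{typeAB}}
\label{AB-section}

Proposition~\ref{Galois}(ii) covers $A_1,A_2,B_2$, so assume $\ell\ge3$. Put $y_i=x_i$ in type $A_{n-1}$ and $y_i=x_i^2$ in type $B_n$. As basic invariants take the elementary symmetric functions of the $y_i$, with signs chosen so that on $Y$
$$
\prod_{i=1}^n(t-y_i)=t^n-at-b.
$$
We normalize $\OO$ by $b=1$. In type $B_n$ it then consists of the signed permutations of $(1,\zeta,\ldots,\zeta^{n-1})$.

For $(a,b)\ne(0,0)$ this trinomial has at least $n-1$ distinct nonzero roots. By Vandermonde's determinant, the power sums of the $y_i$ of degrees $1,\ldots,n-2$ have independent differentials on $Y$ away from the origin. So the complete intersection $Y$ is normal and irreducible.

It remains to understand the equation $u^m=b+\mu a$. The linear case is quick.

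\begin{lemma}\label{linear}
A rational linear form $\eta$ with $\eta^h\in I$ is a multiple of a coordinate.
\end{lemma}

\begin{proof}
The $k$th fundamental weight has $\hgt=k(n-k)$ in type $A_{n-1}$, and $\hgt=2k(n-k)+\binom{k+1}2$ in type $B_n$. This is $h-1$ for the weights conjugate to multiples of a coordinate, and at least $h$ for the others. A positive combination of two or more fundamental weights has larger height than each of them. Now use Lemma~\ref{height}.
\end{proof}

For larger periods in type $B$ we count in two ways the reflections that move $u$. The scheme is that of Nisan and Szegedy's bound \cite{NS} on the number of variables of a Boolean function of low degree. Each such reflection has a large effect on $u$, while the total effect is bounded in terms of the degree.

\begin{proposition}\label{Bperiod}
Let $W=B_n$, let $\delta$ be an odd divisor of $n$ with $1<\delta<n$, and put $m=2n/\delta$. Partition $\{1,\ldots,n\}$ into blocks of size $\delta$. No homogeneous $u\in\CC[V]$ of degree $\delta$ that is symmetric in each block satisfies $u^m=1$ on $\OO$.
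\end{proposition}

\begin{proof}
Suppose that $u$ is such a polynomial. Let $\langle\cdot,\cdot\rangle$ be the Hermitian inner product for the uniform probability measure on $\OO$. Say that a reflection $s$ {\it moves} $u$ if $su\ne u$ as functions on $\OO$.

\smallskip
\noindent{\bf Step 1.} {\it If $s$ moves $u$, then $\Real\langle su,u\rangle\le0$.}

If $su$ is a constant multiple of $u$ on $Y$, the constant is $-1$ and we are done. Assume that it is not. The irreducible projective curve defined by $Y$ has degree $\Delta=2\cdot4\cdots(2n-4)$, and the lines of $C$ are $(2n-2)\Delta$ points on it. For $z^m=1$, write the number of these points at which $su=zu$ as $\delta\Delta-M_z$. Then
$$
\sum_zM_z=m\delta\Delta-(2n-2)\Delta=2\Delta.
$$
B\'ezout's theorem gives $M_z\ge0$. It also gives $M_1\ge\Delta$, because $su-u$ is divisible by the equation of the mirror of $s$, which has no zero on $\OO$. Hence
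$$
(2n-2)\Delta\cdot\Real\langle su,u\rangle=-\sum_z\Real(z)M_z\le-M_1+(2\Delta-M_1)\le0.
$$

\smallskip
\noindent{\bf Step 2.} {\it A bound on the total effect.}

Write $u=\sum_ru_r$, where $u_r$ collects the monomials with exactly $r$ odd exponents. Here $r$ is odd and $r\le\delta\le n/2$. The $u_r$ are orthogonal, and $\sum_r\|u_r\|^2=1$. Let $T'$ be the sum of $1-s$ over the $n$ sign changes, and let $T$ be the sum over all reflections. Then $T'u_r=2ru_r$.

On polynomials of degree $e$ in $k$ variables, the eigenvalues of $\sum_{i<j}(1-(i\,j))$ are at most $ke$. Indeed, each irreducible constituent has a shape with $t\le e$ cells outside its first row. The eigenvalue is $\binom k2$ minus the sum of the contents. For given $t$ this is largest for the hook, where it equals $kt$.

Now put $x_S=\prod_{i\in S}x_i$, and consider the polynomials $x_S\,g(y)$ with $|S|=r$ and $\deg g=(\delta-r)/2$. If exactly one of $i,j$ lies in $S$, the two reflections $x_i\leftrightarrow\pm x_j$ together contribute the scalar $2$ to $T$. Otherwise both act as the transposition $(i\,j)$ on $g$. Since $r\le n-r$, the eigenvalues of $T$ on these polynomials are at most
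$$
2r+2r(n-r)+(n-r)(\delta-r)=2\delta(n-\delta)+r(\delta+2-r)-(\delta-r)(n-2\delta).
$$
Therefore
\begin{equation}\label{total}
\langle Tu,u\rangle\le2\delta(n-\delta)+\sum_rr(\delta+2-r)\|u_r\|^2.
\end{equation}

\smallskip
\noindent{\bf Step 3.} {\it One has $u=u_\delta$ on $\OO$.}

Let $J$ be the set of indices whose sign change moves $u$. It is a union of blocks, and it is nonempty because $\delta$ is odd. By Step 1,
$$
|J|\le\langle T'u,u\rangle=\sum_r2r\|u_r\|^2.
$$
This proves the claim if $|J|\ge2\delta$.

So let $J$ be a single block. The reflections $x_i\leftrightarrow-x_j$ with $i,j\in J$ either all fix $u$ or all move it. If they fix it, then $u$ is even in the variables outside $J$ and has the same parity in all variables of $J$. That parity must be odd, so $u=u_\delta$.

Suppose that they move $u$. The $2\delta(n-\delta)$ reflections $x_i\leftrightarrow\pm x_j$ with $i\in J$ and $j\notin J$ also move $u$, since each conjugates a sign change fixing $u$ to one moving it. Counting the sign changes in $J$ as well, Step 1 and \eqref{total} give
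$$
\binom{\delta+1}2\le\sum_rr(\delta+2-r)\|u_r\|^2.
$$
For odd $r\le\delta$ one has $r(\delta+2-r)\le\binom{\delta+1}2$, with equality only for $r=\delta=3$. So again $u=u_\delta$.

\smallskip
\noindent{\bf Step 4.} {\it The multilinear case.}

We may now write $u=\sum_{|S|=\delta}\gamma_Sx_S$. Decompose the equation $|u|^2=1$ under the group of sign changes. For each nonempty set $Q$ of indices this gives
$$
\sum_{S\triangle S'=Q}\gamma_S\overline{\gamma_{S'}}\,x_S\overline{x_{S'}}=0\qquad\text{on }\OO.
$$
For $Q=\{i,j\}$ inside a block, the left side is $2\Real(x_i\overline{x_j})\sum|\gamma_S|^2$, summed over the sets $S$ containing $i$ but not $j$. Hence $\gamma_S=0$ unless $S$ is a block.

For the union $Q$ of two blocks $S,S'$, we get $\Real(\gamma_S\overline{\gamma_{S'}}x_S\overline{x_{S'}})=0$. Exchanging an entry $1$ in $S$ with an entry $\zeta$ in $S'$ multiplies $x_S\overline{x_{S'}}$ by the nonreal number $\zeta^2$. So $\gamma_S\gamma_{S'}=0$, and $u$ is a single monomial. The same exchange multiplies that monomial by $\zeta$. As $\zeta^m\ne1$, this is a contradiction.
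\end{proof}

In type $A$ we instead expand the equation to third order along $Y$.

\begin{proposition}\label{Aperiod}
In type $A_{n-1}$, case {\rm(II)} of Proposition~\ref{dichotomy} can occur only with $\delta=1$.
\end{proposition}

\begin{proof}
Suppose $\delta>1$. The coordinates of $v$ in each block are permuted freely by the $\delta$th roots of unity, so $\delta$ divides all block sizes. In particular $n\ge2\delta$.

If $n<\delta+4$, then $G/P$ is the Grassmannian of $2$-planes in $\CC^4$ or of $3$-planes in $\CC^6$, and $u$ gives a nonzero rational class of degree $\delta$ with square zero. In the first case the intersection form is definite. In the second, the square of $p\sigma_3+q\sigma_{21}+r\sigma_{111}$ has coefficients $p^2+q^2$ and $q^2+r^2$ on the Schubert classes $\sigma_{33}$ and $\sigma_{222}$. Both cases are thus impossible, and we may assume $n\ge\delta+4$.

Work with polynomials on $\CC^n$, adding $\sum y_i$ to the basic invariants. Write $\mu=\sum\alpha_iy_i$ with $\alpha_i\in\QQ$, and put
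$$
\mu_k=\sum_i\alpha_iy_i^k,\qquad\theta_k=\sum_iy_i^{k+1}\frac\partial{\partial y_i},\qquad\kappa=\frac{n-1}n.
$$
The derivations $\theta_k$ preserve $I$, and $[\theta_1,\theta_2]=\theta_3$.

On the curve $b=1$ in $Y$, the function $a$ is a local parameter at each point of $\OO$. Differentiating $y_i^n=ay_i+1$ gives $n\,dy_i/da=y_i^2/(1+\kappa ay_i)$, that is,
$$
n\frac d{da}=\theta_1-\kappa a\theta_2+\kappa^2a^2\theta_3-\cdots.
$$
Take the logarithmic derivative of $u^m=1+a\mu_1$. The result is
$$
E_1-\kappa aE_2+\kappa^2a^2E_3=O(a^3),\qquad\text{where }E_k=m\theta_ku-\nu_ku
$$
and
$$
\nu_1=n\mu_1,\qquad\kappa\nu_2=n\mu_1^2-\mu_2,\qquad\kappa^2\nu_3=n\mu_1^3-\mu_1\mu_2-\kappa\mu_3.
$$
By \eqref{reduced}, a form of degree at most $n-2$ that vanishes on $\OO$ vanishes on $Y$. As $\deg E_k=\delta+k$, we find in turn that $E_1$ and $E_2$ vanish on $Y$, and that $E_3$ vanishes on $\OO$. So all three lie in $I$.

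The commutation relation now gives $(\nu_3-\theta_1\nu_2+\theta_2\nu_1)u\in I$. This form has degree $\delta+3<n$, so it vanishes on $\OO$, where $u$ has no zero. By \eqref{reduced}, the cubic
\begin{equation}\label{cubic}
\kappa^2(\nu_3-\theta_1\nu_2+\theta_2\nu_1)=n\mu_1^3-(2n-1)\mu_1\mu_2+(n-1)\mu_3
\end{equation}
lies in $I$. It therefore vanishes at every permutation of $(1,\sqrt{-1},-1,-\sqrt{-1},0,\ldots,0)$.

The $\alpha_i$ are not all equal. Otherwise $u^m=b$ on $Y$, whereas $b$ has simple zeros. Each value among the $\alpha_i$ occurs at least twice, since $\mu$ is $K$-invariant. Take two values $\alpha+t$ and $\alpha$ with $t\ne0$. Place $1,\sqrt{-1}$ at positions with the first value, and $-1,-\sqrt{-1}$ at positions with the second. Then \eqref{cubic} gives $t^2=\kappa/2$.

Three real numbers cannot be pairwise equidistant, so there are exactly two values. Since $n\ge6$, one of them, say $\alpha$, occurs at least three times. Now place $1$ at a position with value $\alpha+t$, and the other three roots of unity at positions with value $\alpha$. Then \eqref{cubic} gives $(t-1)(t-\kappa)=0$, which contradicts $t^2=\kappa/2$.
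\end{proof}

\begin{example}\label{twistor}
The algebra $H(B_n,\symm_n)$ is generated by the coefficients of $c(t)=1+c_1t+\cdots+c_nt^n$, subject to $c(t)c(-t)=1$. In particular $c_n^2=0$. For $n$ odd, the polynomial $1+c_nt^n$ satisfies the same equation. So fixing $c_n$ and killing the other generators defines a spherical endomorphism, which is degenerate for $n\ge3$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{typeAB}]
Let $\varphi$ be degenerate. Since $Y$ is irreducible and spans $V$, we are in case (II) of Proposition~\ref{dichotomy}, with $Y'=Y$. The equations \eqref{power} hold modulo $I$, so the image of $\varphi$ lies in $\CC[u]$ and $u^m\in I$.

If $\delta=1$, Lemma~\ref{linear} shows that $u$ is a multiple of a coordinate fixed by $K$. Then \eqref{power} says that $\varphi$ is projective.

If $\delta>1$, then $W=B_n$ by Proposition~\ref{Aperiod}. The coordinates of $v$ are nonzero and no two are opposite. Those in the block of a symmetric factor of $K$ are permuted by the $\delta$th roots of unity, and there is at least one such block. So $\delta$ is odd and divides the sizes of these blocks. It divides $h=2n$, hence $n$, hence the size of the remaining block.

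Lift $u$ to a $K$-invariant polynomial, and subdivide the blocks into blocks of size $\delta$. Proposition~\ref{Bperiod} forces $\delta=n$. Thus $n$ is odd, $K=\symm_n$, and $\varphi$ is spherical. In this case $K$ fixes no coordinate, so no endomorphism is projective, and Example~\ref{twistor} gives existence.
\end{proof}

\section{Type $D$: quadrics, spinor varieties and proof of Theorem~\ref{typeD}}

Call $K$ {\it special} if it is $\symm_{n-1}$, $\symm_n$ or $D_{n-1}$, up to an automorphism of the root system. We treat these groups first. Setting $x_n=0$ turns the coinvariant algebra of $D_n$ into that of $B_{n-1}$, and both groups have $h=2n-2$.

\begin{example}\label{special}
Restriction to $x_n=0$ gives a surjection
$$
H(D_n,\symm_{n-1})\longrightarrow H(B_{n-1},\symm_{n-1}).
$$
It is already surjective on the subalgebra $H(D_n,\symm_n)$. It is bijective there, since this subalgebra and the target both have dimension $2^{n-1}$. So $H(D_n,\symm_{n-1})$ retracts onto a proper subalgebra, and has a degenerate endomorphism. The same isomorphism reduces the case $K=\symm_n$ to Theorem~\ref{typeAB}.

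For the quadric one has
$$
H(D_n,D_{n-1})=\QQ[x,e]/(xe,\ e^2+(-1)^nx^{2n-2}),\qquad\deg x=1,\quad\deg e=n-1.
$$
A degenerate endomorphism kills $x$, and sends $e$ to any nonzero class $pe+qx^{n-1}$ of square zero. The condition is $q^2=(-1)^np^2$. So these endomorphisms are spherical, and they exist exactly for even $n$.
\end{example}

It remains to show that only special groups admit degenerate endomorphisms.

\begin{lemma}\label{coordinate}
Let $n\ge4$. If $H(D_n,K)$ has an idempotent endomorphism $\varepsilon$ with $H_1\cap\ker\varepsilon=\QQ x_n$, then $K$ is special.
\end{lemma}

\begin{proof}
Let $\eta=\sum\eta_ix_i\in\varepsilon(H_1)$, and let $\bar\eta$ be its restriction to $x_n=0$. Suppose that $\bar\eta^k=0$ in the coinvariant algebra of $B_{n-1}$. Averaging over $K$ shows that $\eta^k\in x_nH$, so $\eta^k=\varepsilon(\eta^k)=0$. By Lemma~\ref{height}, the height of $\eta$ in type $D_n$ is at most that of $\bar\eta$ in type $B_{n-1}$. Cancelling the roots of $D_{n-1}$ gives
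$$
\sum_{i<n}|\{\pm:\eta_i\pm\eta_n\ne0\}|\le|\{i<n:\eta_i\ne0\}|.
$$
This forces $\eta_i=\pm\eta_n$ for all $i$. Hence $H_1$ is spanned by $x_n$ and at most one vector of this form. Its pointwise stabilizer $K$ is $D_{n-1}$, or is $\symm_{n-1}$ up to sign changes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{typeD}]
Suppose that $K$ is not special and that $\varphi$ is degenerate. We derive a contradiction.

\smallskip
\noindent{\bf Case 1.} $n=4$.

Replace $\varphi$ by its idempotent. The orbit $\OO$ consists of the signed permutations of $(1,\rho,\rho^2,0)$, with $\rho$ a primitive cube root of unity. Each $N_v$ is the plane fixed by a parabolic subgroup of type $A_2$. If $\varphi(H_1)=0$, then $K$ contains such a subgroup by Proposition~\ref{Galois}(i), and is special. So choose $0\ne\eta\in\varphi(H_1)$.

If $U_0$ lies in two of these planes, it is the line fixed by a parabolic subgroup of type $A_3$. By triality we may assume $U_0=\QQ x_4$, and Lemma~\ref{coordinate} shows that $K$ is special.

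Otherwise, Proposition~\ref{Galois}(iii) and \eqref{distance} show that $|\eta|$ is constant on $\OO$. Varying the signs gives $\eta_i\eta_j=0$ for $i\ne j$, so $\eta$ is a multiple of a coordinate. But a coordinate vanishes at some points of $\OO$ and not at others.

\smallskip
\noindent{\bf Case 2.} $n\ge5$.

The product $x_1\cdots x_n$ is now among the equations of $Y$. The components of $Y$ are $Y_i=Y\cap\{x_i=0\}$, and each is the surface of Section~\ref{AB-section} for $B_{n-1}$. In case (I) of Proposition~\ref{dichotomy}, the idempotent of $\varphi$ has kernel $\QQ x_i$ in degree $1$ for some $i$, and Lemma~\ref{coordinate} applies. So we are in case (II). For each $i$ we get a line $L_i$ in $C/K$, its period $\delta_i$, and a function $u_i$ with
\begin{equation}\label{onYi}
u_i^{m_i}=b+\mu a=y_j^{n-1}+(\mu-y_j)a\qquad\text{on }Y_i,
\end{equation}
where $y_j=x_j^2$ and $j\ne i$ is arbitrary.

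A point $v\in\OO$ has exactly one zero coordinate. As $K\ne D_{n-1}$, some nonzero coordinate lies in the block of a symmetric factor. As in the proof of Theorem~\ref{typeAB}, the period of $\CC v$ is therefore odd, and it divides all block sizes once the position of the zero is removed. It is not $n-1$, since $K$ is not special. So $m_i\ge4$ for all $i$.

Consider the following condition on $i$:
$$
(*)\qquad\mu=y_j\text{ on }Y_i\text{ for some }j\ne i.
$$
It holds if $\delta_i=1$. Indeed, $u_i$ is then a multiple of some $x_j$ by Lemma~\ref{linear}. Evaluating \eqref{onYi} at a point of $\OO\cap Y_i$ shows that $u_i^{h}=y_j^{n-1}$, and $(*)$ follows.

It also holds if $L_i\ne L_j$ for some $j$. In that case $F$ sends $Y_i\cap Y_j$ to the origin, so $u_i$ vanishes there. The projective curve of $Y_i$ is smooth of degree $\Delta=2\cdot4\cdots(2n-6)$. It meets $x_j=0$ in $\Delta$ distinct points, namely the lines of the curve $C$ for $B_{n-2}$, and $a\ne0$ at these points. By \eqref{onYi}, the quadratic form $\mu-y_j$ vanishes to order at least $4$ at each of them. By B\'ezout's theorem it vanishes on $Y_i$.

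On the other hand, $(*)$ cannot hold for all $i$. If it did, then $\mu\equiv y_j$ modulo $x_i$ and $\sum_ky_k$, for each $i$ and some $j\neq i$. So $\mu=\sum\alpha_ky_k$, and deleting any one entry of $(\alpha_1,\ldots,\alpha_n)$ leaves a list of the form $(\alpha+1,\alpha,\ldots,\alpha)$, up to order. Deleting $\alpha_1$, we may assume $\alpha_2=\alpha+1$ and $\alpha_3=\cdots=\alpha_n=\alpha$. Deleting $\alpha_2$ gives $\alpha_1=\alpha+1$. Deleting $\alpha_3$ then gives a contradiction.

Hence all the $L_i$ are the image of one line $\CC v$, whose period $\delta$ is odd and satisfies $1<\delta<n-1$. Let $i$ be the position of the zero of $v$. The blocks of $K$, with $i$ removed, have sizes divisible by $\delta$, and $u_i$ is symmetric in each of them. Lifting $u_i$ to a polynomial with the same symmetry contradicts Proposition~\ref{Bperiod} for $B_{n-1}$.

Together with Example~\ref{special}, this proves the theorem.
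\end{proof}

Borel's presentation holds for every connected subgroup of maximal rank in a compact connected Lie group. For such quotients $H_1$ may be zero, and then Lemma~\ref{height} and Proposition~\ref{Galois} give no information.

\begin{question}
Which homogeneous spaces of maximal rank, for example the inner symmetric spaces of exceptional type, have degenerate endomorphisms?
\end{question}

\end{document}
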